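\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pair}[2]{\langle\!\langle #1,#2\rangle\!\rangle}
\newcommand{\src}[2]{[\![#1]\!]_{#2}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[$L^p$-boundedness of $N$-body wave operators]{$L^p$-boundedness of wave operators \\ for $N$-body Schr\"odinger operators}
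\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for any number of particles in dimension three or higher, with arbitrary masses and Schwartz pair potentials, the wave operators are unitary and bounded in $L^p$ for all $1<p<\infty$ if and only if the Hamiltonian dominates a positive multiple of the kinetic energy. This covers non-negative potentials of any size. The same condition characterises the validity of the free dispersive estimates for $2\leqslant p<\infty$.
\end{abstract}

\maketitle

\section{Introduction and main results}

A quantum particle that scatters off finitely many fixed centres is an idealisation of a system in which all particles but one are infinitely heavy. Centres of finite mass recoil, and one is then led to the $N$-body Hamiltonian
\begin{equation}\label{eq:Nbody}
-\sum_{j=1}^N\frac{1}{2m_j}\Delta_{x_j}+\sum_{j<k}V_{jk}(x_j-x_k)\,,\qquad x_j\in\R^\nu .
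\end{equation}
Its interaction is concentrated near finitely many linear subspaces of the configuration space. For $N\geqslant3$ it does not vanish at infinity, even in the centre of mass frame.

After rescaling the coordinates and removing the centre of mass, \eqref{eq:Nbody} takes the following form, which is the one we study. Let $\nu\geqslant 3$, $X:=\R^n\otimes\R^\nu$, and $d:=n\nu$. Let $(e_a)$ be a finite family of unit vectors spanning $\R^n$, and let $x^a$ be the orthogonal projection of $x\in X$ onto $X^a:=e_a\otimes\R^\nu$. In $L^2(X)$ we consider
\begin{equation}\label{eq:H}
H:=H_0+V\,,\qquad H_0:=-\Delta\,,\qquad V(x):=\sum_aV_a(x^a)\,,
\end{equation}
with real $V_a\in\cS(X^a)$. For \eqref{eq:Nbody} one has $n=N-1$, and $a$ runs over the pairs of particles. Additional fixed centres, that is, external one-body potentials, are included by taking $n=N$.

By Cook's argument the wave operators
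\begin{equation}
W^\pm:=\operatorname*{s-lim}_{t\to\pm\infty}e^{\ii tH}e^{-\ii tH_0}
\end{equation}
exist. When they are unitary, $f(H)=W^\pm f(H_0)(W^\pm)^*$ for all Borel functions $f$. Thus $L^p$-bounds for $W^\pm$ transfer the harmonic analysis of the Laplacian to the interacting system.

For one particle in a decaying potential, or equivalently for $N=2$, such bounds go back to Yajima \cite{Y1,Y2}. That theory now includes scaling-critical potentials and structure formulas \cite{B,BS}, counterexamples for rough potentials \cite{EGG}, and endpoint results in the presence of threshold singularities \cite{ChMY}. For one particle and finitely many fixed point interactions in $\R^3$, Dell'Antonio, Michelangeli, Scandone, and Yajima \cite{DMSY} obtained $L^p$-boundedness for $1<p<3$; see \cite{CoMY} for the plane. Dispersive estimates are also available when the centres move along prescribed straight lines \cite{RSS}.

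For $N\geqslant3$ the $L^2$-theory is classical. Unitarity of $W^\pm$ was proved by Lavine \cite{La} for repulsive forces and by Iorio and O'Carroll \cite{IO} for weak ones, the stationary approach to larger potentials is developed in \cite{Si}, and asymptotic completeness for short-range forces is due to Sigal and Soffer \cite{SS}. The asymptotics of three-body generalised eigenfunctions are described in \cite{Ha}. For \emph{small} pair potentials, Hong \cite{Ho} proved Strichartz estimates, and Yajima \cite{Y3} proved uniform bounds in $L^2$-based Sobolev spaces, allowing time dependence. To our knowledge, neither the $L^p$-boundedness of $W^\pm$ for some $p\neq2$ nor the global $L^{p'}\to L^p$ dispersive estimate has been established for three mutually interacting particles, even for small potentials. Here and below $p'=p/(p-1)$.

Our main result gives both, for all $N$ and without smallness.

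\begin{thm}\label{thm:main}
For the operator \eqref{eq:H} the following are equivalent.
\begin{itemize}
\item[(a)] $H\geqslant\ep H_0$ for some $\ep\in(0,1]$.
\item[(b)] The wave operators $W^\pm$ are unitary in $L^2(X)$ and bounded in $L^p(X)$ for every $p\in(1,\infty)$.
\item[(c)] For every $p\in[2,\infty)$ there is $C_p$ such that
\begin{equation}\label{eq:disp}
\|e^{-\ii tH}f\|_p\leqslant C_p\,|t|^{-d(\frac12-\frac1p)}\|f\|_{p'}\,,\qquad t\neq0\,.
\end{equation}
\end{itemize}
\end{thm}

\begin{rem}
Condition (a) says that the system neither binds nor is on the verge of binding. It holds whenever all $V_a\geqslant0$ and, by Hardy's inequality, whenever their negative parts are small enough. We do not decide the endpoints $p=1,\infty$, and we do not treat systems with bound clusters or with zero-range pair forces.
\end{rem}

The intertwining identity and its inverse $f(H_0)=(W^\pm)^*f(H)W^\pm$ give at once:

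\begin{cor}
If $H\geqslant\ep H_0$ and $p,q\in(1,\infty)$, there is $C$ such that for all bounded Borel functions $f$
\[
C^{-1}\|f(H_0)\|_{L^p\to L^q}\leqslant\|f(H)\|_{L^p\to L^q}\leqslant C\|f(H_0)\|_{L^p\to L^q}\,.
\]
\end{cor}

In this range of exponents $H$ therefore has the same spectral multipliers, uniform Sobolev inequalities, and wave and Klein--Gordon decay rates as $-\Delta$ on $\R^d$. The intertwining identity also transfers the homogeneous and retarded Strichartz estimates of \cite{KT}, the endpoint included.

Our starting point is the scheme of \cite{DMSY}. There, each singular centre contributes a one-dimensional singular integral, controlled by power weights of Muckenhoupt type, and the centres are coupled by free propagation from one to another. We apply this scheme to singular interactions on \emph{hyperplanes}. Every pair potential is a superposition of $\delta'$-interactions on hyperplanes, a decomposition which is implicit in Yajima's formula \cite{Y1} for the first Born term.

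The first key ingredient is a norm on Cauchy data on a hyperplane which is controlled, for a free wave, by the $L^p$-norm of the initial datum. For $p=2$ it is a local smoothing norm, akin to the lateral norms of Ionescu and Kenig \cite{IK}. We show that free propagation between hyperplanes is bounded in these norms, on average. After the time inversion $t\mapsto1/t$ and the angular substitution of Sommerfeld's diffraction theory, it becomes a Cauchy integral between Lipschitz curves. This settles the case of weak coupling.

The second ingredient removes the smallness. We combine an expansion in connected terms, in the tradition of the Weinberg--van Winter equation \cite{RS4,Si}, with an inversion argument of Wiener type. Wiener's theorem was brought to two-body wave operators by Beceanu \cite{B}. Here we use interpolation to turn errors that are small in $L^2$ into errors that are small in $L^p$, which reduces the inversion to that of a finite matrix over a commutative Banach algebra.

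The material is organised as follows. Section \ref{sec:prel} collects notation and known tools. Section \ref{sec:hyp} introduces the hyperplane representation and the norms. Section \ref{sec:weak} contains the basic estimate and the weak coupling case. The implication (a)$\Rightarrow$(b) is proved in Section \ref{sec:gen}, and (c)$\Rightarrow$(a) in Section \ref{sec:nec}. The implication (b)$\Rightarrow$(c) is immediate from the free dispersive estimate.

\section{Preliminaries and notation}\label{sec:prel}

We write $\la x\ra=(1+|x|^2)^{1/2}$, $D=-\ii\nabla$, $x_a=x-x^a$, $H_0^a=(D^a)^2$, and $\C^-$ for the open lower half plane. The scalar products of $L^2(X)$ and $L^2(\R_+\times X)$ are $\la\cdot,\cdot\ra$ and $\pair{\cdot}{\cdot}$, anti-linear in the first entry. On any Euclidean space, $\chi$ is a fixed real smooth radial function, equal to $1$ for $|x|\leqslant1$ and to $0$ for $|x|\geqslant2$. By $J_\epsilon$ we denote convolution in $x$ with an even, non-negative approximate identity in $C_0^\infty(X)$. The exponents $p,q$ always lie in $(1,\infty)$, and constants may depend on them. We set
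\[
w_a:=\la x^a\ra^{-\nu},\qquad w:=\Big(\sum_aw_a^2\Big)^{1/2},\qquad\cH:=L^2(X,w^2\ud x)\,.
\]
Note that $|V_a|\leqslant Cw_a^2$ and $w(x+h)\leqslant C\la h\ra^\nu w(x)$.

The following facts are known.

\begin{thm}\label{thm:known}~
\begin{itemize}
\item[(i)] If $-1<s<p-1$, a Fourier multiplier of bounded variation is bounded in $L^p(\R,|\rho|^s\ud\rho)$, with norm controlled by its supremum and its variation.
\item[(ii)] A Fourier multiplier $M\in C^d(\R^d)$ has norm at most $C\max_{|\beta|\leqslant d}\|\xi^\beta\partial^\beta M\|_\infty$ in $L^p(\R^d)$.
\item[(iii)] If $\Gamma,\Gamma'\subset\C$ are disjoint graphs with Lipschitz constant at most $1$, the kernel $(\zeta-\zeta')^{-1}$ defines an operator $L^p(\Gamma')\to L^p(\Gamma)$, with respect to arc length, whose norm is bounded in terms of $p$ only.
\item[(iv)] If $P\neq0$ is a polynomial of degree at most $2$ on $\R^m$, $\|P\|$ is the largest modulus of its coefficients, and $0<s<\frac12$, then $\int_{|\eta|<2}|P|^{-s}\ud\eta\leqslant C_{m,s}\|P\|^{-s}$.
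\item[(v)] For $H$ as in \eqref{eq:H} and $E>0$, the operator $\la x\ra^{-1}(E\pm\ii\eta-H)^{-1}\la x\ra^{-1}$ remains bounded as $\eta\downarrow0$.
\item[(vi)] If $w(z-H_0)^{-1}w$ and $w(z-H)^{-1}w$ are uniformly bounded for $z\in\C^-$, then $W^\pm$ are unitary and $\int_\R\|we^{-\ii tH}f\|_2^2\,\ud t\leqslant C\|f\|_2^2$.
\end{itemize}
\end{thm}

Part (i) follows from the weighted bound for the Hilbert transform, by writing the multiplier as an average of indicators of half lines. Part (ii) is the Marcinkiewicz theorem; see \cite{Gr} for both. Part (iii) is due to Coifman, McIntosh, and Meyer \cite{CMM} and David \cite{Da}, and part (iv) to Ricci and Stein \cite{RiS}. Part (v) is the limiting absorption principle \cite{PSS,ABG}, combined with the absence of positive eigenvalues and thresholds \cite{FH}. Part (vi) is Kato's theory of smooth operators \cite{K,RS4}.

Let $\cU=\cU(X)$ be the space of smooth functions $[0,\infty)\to\cS(X)$ that vanish for large $t$, with its usual topology. On $\cU$ we define the continuous operators
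\begin{equation}
(Gu)(t):=\ii\int_0^\infty e^{\ii sH_0}u(t+s)\,\ud s\,,\qquad K_a:=GV_a\,,\qquad K:=GV.
\end{equation}
An operator $(Au)(t)=A_0u(t)+\int_0^\infty k(s)u(t+s)\,\ud s$, with $k$ polynomially bounded, has the \emph{symbol} $A(z):=A_0+\int_0^\infty k(s)e^{-\ii zs}\ud s$, $z\in\C^-$. Symbols multiply under composition, and $G(z)=(z-H_0)^{-1}$. We put
\[
\|A\|_{(w)}:=\sup_{z\in\C^-}\|A(z)\|_{\mathcal B(\cH)}\,.
\]
By Plancherel's theorem, this bounds the norm of $A$ in $L^2(\R_+;\cH)$.

The next Lemma is a variant of the estimates of \cite{IO}. Let $\Omega$ be the compact set $\overline{\C^-}\cup\{\infty\}$.

\begin{lem}\label{lem:free}~
\begin{itemize}
\item[(i)] One has $\int_\R\|we^{\ii tH_0}f\|_2^2\,\ud t\leqslant C\|f\|_2^2$. The family $wG(z)w$ is uniformly bounded and extends strongly continuously to $\Omega$, with value $0$ at $\infty$.
\item[(ii)] As $R\to\infty$, the operators $wG(z)\chi(RD^a)w_a$ and $w_a\chi(RD^a)G(z)w$ tend to $0$ in norm, uniformly in $z\in\C\setminus\R$.
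\end{itemize}
\end{lem}

\begin{proof}
Let $R\geqslant0$. The kernel of $e^{\ii tH_0^a}\chi(RD^a)$ on $X^a$ is $O((|t|+R^2)^{-\nu/2})$. If $X^b$ is not orthogonal to $X^a$, then $w_b$ is square integrable in $x^a$, uniformly in $x_a$. Hence
\begin{equation}\label{eq:IO}
\|w_b\,e^{\ii tH_0^a}\chi(RD^a)w_a\|\leqslant C(1+|t|+R^2)^{-\nu/2}\qquad(X^b\not\perp X^a)\,.
\end{equation}
Here $H_0^a$ may be replaced by $H_0$, because $H_0-H_0^a$ commutes with $w_a$. Taking $b=a$ and $\chi^2$ in place of $\chi$, the $TT^*$ argument gives
\[
\int_\R\|w_ae^{\ii tH_0^a}\chi(RD^a)f\|_2^2\,\ud t\leqslant C(1+R)^{-1}\|f\|_2^2\,.
\]
If $X^b\perp X^a$, commuting the factors gives
\[
|\la f',w_be^{\ii tH_0}\chi(RD^a)w_af\ra|\leqslant\|w_be^{-\ii tH_0^b}f'\|_2\,\|w_ae^{\ii tH_0^a}\chi(RD^a)f\|_2\,.
\]
In both cases the integral in $t$ of the left side is at most $C(1+R)^{-1/2}\|f\|_2\|f'\|_2$. This proves (ii) and, with $R=0$, the bounds in (i). For $f\in C_0^\infty(X)$ the function $\|we^{\ii tH_0}wf\|_2$ is integrable, so the last assertion of (i) follows from the Riemann--Lebesgue lemma and density.
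\end{proof}

A \emph{subsystem} is a subspace $Z\subset X$ which is a sum of some of the $X^a$; we allow $Z=\{0\}$. Put $V^Z:=\sum_{X^a\subset Z}V_a$. For $Z\neq\{0\}$ the operator $H^Z:=-\Delta_Z+V^Z$ in $L^2(Z)$ is again of the form \eqref{eq:H}.

\begin{lem}\label{lem:sub}
Each of the conditions {\rm(a)} and {\rm(c)} passes from $H$ to $H^Z$.
\end{lem}

\begin{proof}
Choose $h\in Z^\perp$ with $h^a\neq0$ whenever $X^a\not\subset Z$. Then $V(x+Rh)\to V^Z(x)$ pointwise and boundedly as $R\to\infty$, and the propagators converge strongly. So each condition passes to $H_0+V^Z$. Now test on $f\otimes e^{-|y|^2/s}$, where $y\in Z^\perp$, letting $s\to\infty$ for (a) and taking $s=|t|$ for (c).
\end{proof}

\begin{lem}\label{lem:runge}
Let $A_1,\dots,A_r$ be elements of unital Banach algebras such that $1-gA_i$ is invertible for all $g\in[0,1]$. There are polynomials $q_k$ with $q_k(A_i)\to(1-A_i)^{-1}$ for every $i$. In particular, there is a polynomial $e$ with $e(1)=1$ for which all $\|e(A_i)\|$ are as small as we please.
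\end{lem}

\begin{proof}
The spectra lie in the simply connected domain $\C\setminus[1,\infty)$. Approximate $(1-\zeta)^{-1}$ there by Runge's theorem, and take $e(\zeta)=1-q_k(\zeta)(1-\zeta)$.
\end{proof}

\section{Hyperplane representation of the interactions}\label{sec:hyp}

\subsection{Potentials as superpositions of singular interactions}

An oriented hyperplane $\Pi$ is given by a unit vector $\omega\in X$ and $c\in\R$. We write $\ell_\Pi(x):=\omega\cdot x-c$, $\delta_\Pi:=\delta(\ell_\Pi)$, and $\delta'_\Pi:=\delta'(\ell_\Pi)$. Fix $\sigma:=\frac1{15}$. For a complex measure $\mu$ on the set of hyperplanes, put
\begin{equation}\label{eq:adm}
[\mu]:=\sup_{\omega_0,y,\rho}\int\frac1{|\omega_0\wedge\omega|}\Big(1+\frac{\ell_\Pi(y)^2}{\big|\,\ell_\Pi(y)^2+\rho\,|\omega_0\wedge\omega|^2\big|}\Big)^{\sigma}\ud|\mu|(\Pi)\,,
\end{equation}
where $|\omega_0|=1$, $y\in X$, and $\rho\in\R\setminus\{0\}$. This quantity is translation invariant and dominates the total mass of $|\mu|$. For a function $U$ on $X$, let $\|U\|_{\mathfrak B}$ be the infimum of $[\mu]$ over all representations
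\begin{equation}\label{eq:rep}
U=\int\delta'_\Pi\,\ud\mu(\Pi)\,.
\end{equation}

\begin{lem}\label{lem:ridge}
Let $L:X\to\R^m$ be linear with $\|L\|\leqslant1$, and suppose that $L^T$ is isometric on a three-dimensional subspace. Then, with $C$ independent of $L$,
\[
\|U\circ L\|_{\mathfrak B}\leqslant C\max_{|\beta|\leqslant2}\big\|\la\xi\ra^{m+1}\partial^\beta\widehat U\big\|_\infty\,.
\]
In particular $\|V_a\|_{\mathfrak B}$, $\|w_a^2\|_{\mathfrak B}$, and $\sup_{R\geqslant1}\|V_a(x^a)\chi(x_a/R)\|_{\mathfrak B}$ are finite.
\end{lem}

\begin{proof}
Normalise the maximum to $1$. Fourier inversion in polar coordinates gives
\[
U(x)=\int_{1<|\eta|<2}(\partial_ch)(\eta,\eta\cdot x)\,\ud\eta\,,\qquad h(\eta,c):=C_m|\eta|^m\int_0^\infty\widehat U(r\eta)\,r^{m-2}e^{\ii rc}\,\ud r\,,
\]
for a complex constant $C_m$. Since $m\geqslant3$, two integrations by parts give $|h|\leqslant C\la c\ra^{-2}$. With $k:=L^T\eta$ we obtain
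\[
U(Lx)=\iint h(\eta,c)\,|k|^{-2}\,\delta'\Big(\frac{k\cdot x-c}{|k|}\Big)\,\ud c\,\ud\eta\,.
\]
It thus suffices to bound, uniformly in $c,\omega_0,y,\rho$, the integral
\[
\int_{|\eta|<2}\frac{1}{|k|\,|\omega_0\wedge k|}\Big(1+\frac{P_1}{|P_1+\rho P_2|}\Big)^\sigma\ud\eta\,,
\]
where $P_1:=(k\cdot y-c)^2$ and $P_2:=|\omega_0\wedge k|^2$.

By the min-max principle, the quadratic forms $|k|^2$ and $P_2$ in $\eta$ have, respectively, at least three and two eigenvalues $\geqslant1$. So on the ball $|\eta|<2$ the function $|k|^{-1}$ is bounded in $L^r$ for $r<3$, and $|\omega_0\wedge k|^{-1}$ for $r<2$. The three-dimensional subspace contains a unit vector $\eta$ with $k\cdot y=k\cdot\omega_0=0$, and there the quadratic part of $P:=P_1+\rho P_2$ equals $\rho$. Hence $|\rho|\leqslant C\|P\|$, and so $\|P_1\|\leqslant C\|P\|$. As $7\sigma<\frac12$, Theorem \ref{thm:known}(iv) bounds the last factor in $L^7$. H\"older's inequality concludes the proof, since $\frac13+\frac12+\frac17<1$.
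\end{proof}

\subsection{Norms of Cauchy data}

Fix $\Pi$ and write $x=y+\ell\omega$ with $y\in\Pi$. From now on $\tau=1/(4t)$. For $F\in\cU(\Pi)$ and $j\in\{0,1\}$ set
\[
(\Phi_jF)(\tau):=t^{j+\frac12}e^{-\ii t\Delta_\Pi}F(t)\quad(\tau>0)\,,\qquad(\Phi_jF)(\tau):=0\quad(\tau\leqslant0)\,.
\]
This is a smooth $\cS(\Pi)$-valued function whose $l$-th derivative is $O(\la\tau\ra^{-j-\frac12-l})$. Hence
\[
(\Phi_jF)(\tau,y)=\int_\R e^{\ii\tau\rho}(\cF_jF)(\rho,y)\,\ud\rho\,,
\]
where $|\rho|^{(1-j)/2}\cF_jF$ is bounded and rapidly decreasing. We define
\begin{equation}\label{eq:N}
N_{j,p}(F):=\Big(\int_\Pi\int_\R\big||\rho|^{\frac{1-j}2}(\cF_jF)(\rho,y)\big|^p\,\frac{\ud\rho}{|\rho|^{1/2}}\,\ud y\Big)^{1/p}.
\end{equation}
This is a continuous norm on $\cU(\Pi)$. The weights in $\rho$ are $|\rho|^{(p-1)/2}$ and $|\rho|^{-1/2}$, and Theorem \ref{thm:known}(i) applies to both. Since $|\ud t|=4t^2|\ud\tau|$,
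\begin{equation}\label{eq:parseval}
\int_0^\infty\la F(t),F'(t)\ra_{L^2(\Pi)}\,\ud t=8\pi\iint\overline{\cF_jF}\;\cF_{1-j}F'\,\ud\rho\,\ud y\,.
\end{equation}

For $f_\pm\in L^2(X)\cap L^p(X)$ consider the following $L^2(\Pi)$-valued distribution on $t>0$:
\[
E_j(f_+,f_-):=\sum_\pm\partial_\ell^j\,e^{\ii t(\Delta_\Pi\pm\partial_\ell^2)}f_\pm\big|_{\ell=0}\,.
\]

\begin{lem}\label{lem:data}
Every $F\in\cU(\Pi)$ equals $E_j(f_+,f_-)$ for some $f_\pm\in L^2\cap L^p$ with $\|f_\pm\|_p\leqslant CN_{j,p}(F)$. Conversely, if $F=\chi(t/t_0)E_j(f_+,f_-)$ belongs to $\cU(\Pi)$, then $N_{j,p}(F)\leqslant C\sum_\pm\|f_\pm\|_p$, uniformly in $t_0>0$. In particular, multiplication by $\chi(t/t_0)$ is uniformly bounded for $N_{j,p}$.
\end{lem}

\begin{proof}
The kernel of the one-dimensional propagator gives, with constants $c_j^\pm\neq0$,
\[
t^{j+\frac12}e^{-\ii t\Delta_\Pi}E_j(f_+,f_-)=\sum_\pm c_j^\pm\int_\R\ell^je^{\pm\ii\tau\ell^2}f_\pm(y+\ell\omega)\,\ud\ell=\int_\R e^{\ii\tau\rho}\varphi(\rho,y)\,\ud\rho
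\]
for $\tau>0$. Here, for $\ell>0$,
\[
\ell^{1-j}\varphi(\pm\ell^2,y)=\tfrac12c_j^\pm\big(f_\pm(y+\ell\omega)+(-1)^jf_\pm(y-\ell\omega)\big)\,,
\]
and $|\rho|^{-1/2}|\ud\rho|=2\,\ud\ell$. For the first assertion take $\varphi=\cF_jF$ and solve for $f_\pm$ of parity $(-1)^j$ in $\ell$. For the second, note that $\cF_jF$ arises from $\varphi$ through the multiplier $\mathbf 1_{\tau>0}\,\chi(1/(4t_0\tau))$, which is smooth and has uniformly bounded variation.
\end{proof}

\subsection{The spaces $Y^p$}

A \emph{field} is a family $\bF=(F_0^\Pi,F_1^\Pi)_\Pi$ with $F_j^\Pi=u_j^\Pi|_\Pi$, where $\Pi\mapsto u_j^\Pi$ is a Borel map into a bounded subset of $\cU$. An example is $\gamma u:=(u|_\Pi,\partial_\omega u|_\Pi)_\Pi$ for $u\in\cU$. For a finite measure $\mu\geqslant0$ we set
\[
\|\bF\|_{p,\mu}^p:=\sum_{j=0}^1\int N_{j,p}(F_j^\Pi)^p\,\ud\mu\,,\qquad S_\mu\bF:=\int\big(\partial_\omega(F_0^\Pi\delta_\Pi)-F_1^\Pi\delta_\Pi\big)\,\ud\mu\,.
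\]
Then $J_\epsilon S_\mu\bF\in\cU$. For $u\in\cU$ and a continuous operator $B$ on $\cU$ we define
\[
\|u\|_{Y^p}:=\sup_{\mu}\|\gamma u\|_{p,\mu}\,,\qquad\src Bp:=\sup_{\mu,\,\epsilon}\ \sup_{\|\bF\|_{p,\mu}\leqslant1}\|BJ_\epsilon S_\mu\bF\|_{Y^p}\,,
\]
where $\mu$ runs over the positive measures with $[\mu]\leqslant1$. The norm $\|\cdot\|_{Y^p}$ is finite and continuous on $\cU$. We let $Y^p$ be the completion, and write $\|A\|_{(p)}$ for the operator norm in $Y^p$. Clearly $\src{AB}p\leqslant\|A\|_{(p)}\src Bp$.

Let $(mu)(t)=m_0u(t)+\int_0^\infty k(s)u(t+s)\,\ud s$, with $m_0\in\C$ and $k$ scalar and polynomially bounded. We call $m$ a \emph{regular multiplier} if
\[
|m|_*:=\max_{l\leqslant d}\,\sup_{z\in\C^-}\la z\ra^l|m^{(l)}(z)|<\infty\,.
\]

\begin{lem}\label{lem:Y}~
\begin{itemize}
\item[(i)] $\|\chi(t/t_0)e^{-\ii tH_0}f\|_{Y^p}\leqslant C\|f\|_p$ for $f\in\cS(X)$ and $t_0>0$.
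\item[(ii)] The operators $J_\epsilon$, $\chi(D/R)$, and $\chi(RD^a)$ are uniformly bounded in $Y^p$.
\item[(iii)] $\|m\,\chi(D/R)\|_{(p)}\leqslant C_R|m|_*$ for every regular multiplier $m$.
\end{itemize}
\end{lem}

\begin{proof}
Part (i) is Lemma \ref{lem:data} with $f_-=0$. Part (ii) holds because translations in $x$ are isometries of $Y^p$.

For (iii), let $F=\partial_\omega^j\chi(D/R)u|_\Pi$ and write $F=E_j(f_+,f_-)$ as in Lemma \ref{lem:data}. Let $m_\eta$ be obtained by replacing $k(s)$ with $e^{-\eta s}k(s)$. Since $F=\chi(D_\Pi/2R)F$, we have $m_\eta F=E_j(M_+(D)f_+,M_-(D)f_-)$, where
\[
M_\pm(\xi):=m(\xi_\Pi^2\pm\xi_\ell^2-\ii\eta)\,\chi(\xi_\Pi/2R)\,.
\]
On the support of $M_\pm$ one has $\xi_\ell^2\leqslant C_R\la\xi_\Pi^2\pm\xi_\ell^2\ra$. So $M_\pm(D)$ has norm at most $C_R|m|_*$ in $L^p$, by Theorem \ref{thm:known}(ii). As $m_\eta F$ vanishes for large $t$, Lemma \ref{lem:data} gives $N_{j,p}(m_\eta F)\leqslant C_R|m|_*N_{j,p}(F)$. Let $\eta\downarrow0$ and use (ii).
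\end{proof}

\begin{lem}\label{lem:dual}~
\begin{itemize}
\item[(i)] Uniformly in $\mu$, the norm $\|\gamma u\|_{p,\mu}$ is comparable to the supremum of $|\pair{S_\mu\bF}{u}|$ over $\|\bF\|_{p',\mu}\leqslant1$. The supremum may be restricted to fields that vanish near $t=0$.
\item[(ii)] If $\frac1p=\frac\vartheta2+\frac{1-\vartheta}q$ with $0<\vartheta<1$, then $\src Bp\leqslant C\src B2^\vartheta\,\src Bq^{1-\vartheta}$.
\end{itemize}
\end{lem}

\begin{proof}
The map $\bF\mapsto(|\rho|^{(1-j)/2}\cF_jF_j^\Pi)$ is an isometry into $L^p$ of a measure space which does not depend on $p$. Its image lies in the range of the projection $\mathcal P$ induced by the multiplier $\mathbf 1_{\tau>0}$. By Theorem \ref{thm:known}(i), $\mathcal P$ is bounded for every $p$.

We claim that the fields vanishing near $t=0$ have dense image in $\mathcal P(L^p\cap L^q)$. Consider the functions $|\rho|^{(1-j)/2}\varphi(\rho)h(y)\mathbf 1_A(\Pi)$, with $A$ Borel, $h\in C_0^\infty(X)$, and $\widehat\varphi\in C_0^\infty(\R)$. They span a dense subspace of $L^p\cap L^q$. We may also require that $\widehat\varphi$ vanish near $0$, because the norm of $\chi(RD_\rho)\varphi$ in $L^p(|\rho|^s\ud\rho)$ is $O(R^{(s+1)/p-1})$, which tends to $0$. The projection of such a function is the image of a field vanishing near $t=0$. This proves the claim.

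Now (i) follows from $L^p$-duality and \eqref{eq:parseval}, since
\[
\pair{S_\mu\bF}{u}=-\int\!\!\int_0^\infty\big(\la F_0^\Pi,\partial_\omega u\ra_{L^2(\Pi)}+\la F_1^\Pi,u\ra_{L^2(\Pi)}\big)\,\ud t\,\ud\mu\,.
\]
For (ii), fix $\epsilon$ and the measures on the source and on the target side. By the claim, $\bF\mapsto\gamma BJ_\epsilon S_\mu\bF$ extends consistently to $\mathcal PL^2$ and $\mathcal PL^q$. Compose it with $\mathcal P$ and apply the Riesz--Thorin theorem.
\end{proof}

\begin{lem}\label{lem:mult}
Let $U$ be smooth with bounded derivatives and given by \eqref{eq:rep}. Then
\begin{gather}
\|BUu\|_{Y^p}\leqslant\src Bp\,[\mu]^{1/p'}\|\gamma u\|_{p,|\mu|}\,,\qquad\|BU\|_{(p)}\leqslant\src Bp\,\|U\|_{\mathfrak B}\,,\label{eq:BU}\\
|\pair{v}{Uu}|\leqslant C\|U\|_{\mathfrak B}\|v\|_{Y^{p'}}\|u\|_{Y^p}\,.\label{eq:form}
\end{gather}
If $T$ has its kernel in $\cS(X\times X)$, then
\begin{equation}\label{eq:BT}
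\|BT\|_{(p)}\leqslant C(T)\,\src Bp\,,
\end{equation}
where $C(T)$ is a Schwartz seminorm of the kernel.
\end{lem}

\begin{proof}
Write $\mu=[\mu]\,h\,\mu_1$, with $|h|=1$, $\mu_1\geqslant0$, and $[\mu_1]=1$. Since $u\,\delta_\Pi'=\partial_\omega(u\,\delta_\Pi)-(\partial_\omega u)\delta_\Pi$, we have $Uu=[\mu]S_{\mu_1}(h\gamma u)$. Also $J_\epsilon Uu\to Uu$ in $\cU$. This gives \eqref{eq:BU} and, by Lemma \ref{lem:dual}(i), also \eqref{eq:form}. Finally, $(Tu)(x)=\int T(x,x-y)u(x-y)\,\ud y$, and Lemma \ref{lem:ridge} gives $\|T(\cdot,\cdot-y)\|_{\mathfrak B}\leqslant C(T)\la y\ra^{-d-1}$. So \eqref{eq:BT} follows from \eqref{eq:BU}.
\end{proof}

\section{$L^p$-bounds for the weak coupling case}\label{sec:weak}

\subsection{Free propagation between hyperplanes}

The basic estimate of this work is the following.

\begin{prop}\label{prop:G}
For every $p\in(1,\infty)$ one has $\src Gp<\infty$. Consequently $\|K_a\|_{(p)}\leqslant C\|V_a\|_{\mathfrak B}$.
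\end{prop}

We begin with an estimate in the plane. Let $(r,\ell)$ and $(r',\ell')$ be Cartesian coordinates on $\R^2$, rotated by $\theta\in(0,\pi)$ with respect to each other:
\begin{equation}\label{eq:rot}
\ell=\frac{r'-r\cos\theta}{\sin\theta}\,,\qquad\ell'=\frac{r'\cos\theta-r}{\sin\theta}\,,\qquad r^2+\ell^2=r'^2+\ell'^2\,.
\end{equation}
The area element is $\ud r\,\ud r'/\sin\theta$. For $z\in\C^-$ let $\kappa(r):=\sqrt{z-r^2}$, taken in the open fourth quadrant, and put
\[
\|h\|_{q,z}^q:=\int_\R|h(r)|^q\Big(1+\frac{r^2}{|z|}\Big)^\sigma\frac{\ud r}{|\kappa(r)|}\,.
\]

\begin{lem}\label{lem:plane}
For $f,f'\in\cS(\R)$ and $j,j'\in\{0,1\}$, uniformly in $z$ and $\theta$,
\[
\Big|\iint\frac{\ell^j\,\ell'^{j'}f(r)f'(r')}{r^2+\ell^2-z}\,\frac{\ud r\,\ud r'}{\sin\theta}\Big|\leqslant\frac C{\sin\theta}\,\|\kappa^jf\|_{p',z}\,\|\kappa^{j'}f'\|_{p,z}\,.
\]
\end{lem}

\begin{proof}
Let $\lambda:=\kappa(0)$ and $\alpha:=\arcsin(r/\lambda)$, with the principal branch. Then
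\[
r=\lambda\sin\alpha\,,\qquad\kappa=\lambda\cos\alpha\,,\qquad\ud\alpha=\ud r/\kappa\,,\qquad|\operatorname{Re}\alpha|<\pi/2\,.
\]
Since $1/\kappa$ lies in the first quadrant, $\alpha$ runs along a graph $\Gamma$ over the line $e^{\ii\pi/4}\R$ with Lipschitz constant at most $1$. Moreover $\Gamma=-\Gamma$. Define $\kappa'$ and $\alpha'$ from $r'$ in the same way, and put $h:=\kappa^jf$, $h':=\kappa'^{j'}f'$. The integral equals $\int_\Gamma\int_\Gamma k\,h\,h'\,\ud\alpha\,\ud\alpha'$, where
\[
k=\frac{\ell^j\kappa^{1-j}}{(\ell^2-\kappa^2)\sin\theta}\,\ell'^{j'}\kappa'^{1-j'}=\frac12\Big(\frac1{r'-r_+}-\frac{(-1)^j}{r'-r_-}\Big)\ell'^{j'}\kappa'^{1-j'}\,.
\]
Here $r_\pm:=r\cos\theta\pm\kappa\sin\theta=\lambda\sin(\alpha\pm\theta)$ is never real. We also have
\[
\kappa'=\lambda\cos\alpha'\,,\qquad\ell'=(r'-r_\pm)\cot\theta\pm\lambda\cos(\alpha\pm\theta)\,.
\]
So $k$ is a linear combination, with numerical coefficients, of $\cot\theta$ and of
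\[
\frac{\cos\alpha'+\cos\beta}{\sin\alpha'-\sin\beta}=\cot\frac{\alpha'-\beta}2\,,\qquad\frac{\cos\alpha'-\cos\beta}{\sin\alpha'-\sin\beta}=\cot\frac{\alpha'+\beta+\pi}2\,,
\]
with $\beta=\alpha\pm\theta$. No pole is attained, because $\sin\alpha'\neq\sin\beta$.

On the strip $|\operatorname{Re}\zeta|\leqslant3\pi$ the function $\cot(\zeta/2)-\sum_{|l|\leqslant1}2(\zeta-2\pi l)^{-1}$ is bounded. Thus $k$ is a sum of Cauchy kernels between $\Gamma$ and disjoint translates of $\Gamma$, plus a function bounded by $C/\sin\theta$. By Theorem \ref{thm:known}(iii) the integral is at most
\[
C\|h\|_{L^{p'}(\Gamma)}\|h'\|_{L^p(\Gamma)}+\frac C{\sin\theta}\|h\|_{L^1(\Gamma)}\|h'\|_{L^1(\Gamma)}\,.
\]
Finally $\|h\|_{L^1(\Gamma)}\leqslant C\|h\|_{q,z}$ by H\"older's inequality, because for $s>0$
\[
\int_\R\Big(1+\frac{r^2}{|z|}\Big)^{-s}\frac{\ud r}{|\kappa|}\leqslant\int_\R\frac{\ud r}{(1+r^2)^s|1-r^2|^{1/2}}<\infty\,.\qedhere
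\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:G}]
Let $\mu,\mu'\geqslant0$ with $[\mu],[\mu']\leqslant1$. By Lemma \ref{lem:dual}(i) we have to prove
\begin{equation}\label{eq:bil}
|\pair{S_\mu\bF}{GJ_\epsilon S_{\mu'}\bF'}|\leqslant C\|\bF\|_{p',\mu}\|\bF'\|_{p,\mu'}
\end{equation}
for fields $\bF$ that vanish on some interval $t\leqslant2t_0$. The left side does not change if $\bF'$ is multiplied by $1-\chi(t/t_0)$. By Lemma \ref{lem:data} we may therefore assume that $\bF'$ also vanishes near $t=0$.

The pairing in \eqref{eq:bil} is an integral over pairs $(\Pi,\Pi')$, and by \eqref{eq:adm} the parallel pairs form a null set. Fix a pair whose normals form an angle $\theta\in(0,\pi)$. Fix $j,j'\in\{0,1\}$, and put $F:=F^\Pi_{1-j}$, $\Phi:=\Phi_{1-j}F$, and $\varphi:=\cF_{1-j}F$. Define $\Phi'$ and $\varphi'$ likewise from $\bF'$, $\Pi'$, and $j'$. All four are Schwartz functions. The one-dimensional propagator gives
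\[
\big(e^{\ii tH_0}\partial_\omega^j(F(t)\delta_\Pi)\big)(x)=c_j\,t^{-2}\,\ell^je^{-\ii\tau\ell^2}\Phi(\tau,y)\,,\qquad x=y+\ell\omega\,.
\]
Write also $x=y'+\ell'\omega'$ with $y'\in\Pi'$. Without $J_\epsilon$, the contribution of $(\Pi,\Pi',j,j')$ is thus a constant times
\[
\mathcal I:=\int_X\iint_{\tau'<\tau}\ell^j\ell'^{j'}e^{\ii\tau\ell^2-\ii\tau'\ell'^2}\,\overline{\Phi(\tau,y)}\,\Phi'(\tau',y')\,\ud\tau\,\ud\tau'\,\ud x\,.
\]
This integral converges absolutely, since the projections $y$ and $y'$ determine $x$. With $J_\epsilon$, the contribution is an average of such integrals over translates of the primed data. As $[\mu']$ is translation invariant, it suffices to bound $\iint|\mathcal I|\,\ud\mu\,\ud\mu'$.

Write $x=(x_\parallel,r,\ell)$ with $x_\parallel\in\Pi\cap\Pi'$, so that $y=(x_\parallel,r)$, $y'=(x_\parallel,r')$, and \eqref{eq:rot} holds. We have
\[
e^{-\ii\tau\ell^2}\Phi(\tau,y)=\int_\R e^{\ii\tau s}\varphi(s+\ell^2,y)\,\ud s\,.
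\]
Insert the factor $e^{-\eta(\tau-\tau')}$ in $\mathcal I$, apply Plancherel's theorem in $\tau$, and substitute $E=s+r^2+\ell^2=s+r'^2+\ell'^2$. This gives
\[
\mathcal I=2\pi\ii\lim_{\eta\downarrow0}\iint\ud E\,\ud x_\parallel\iint\frac{\ell^j\ell'^{j'}\,\overline{\varphi(E-r^2,y)}\,\varphi'(E-r'^2,y')}{r^2+\ell^2-(E-\ii\eta)}\,\frac{\ud r\,\ud r'}{\sin\theta}\,.
\]
We apply Lemma \ref{lem:plane} with $z=E-\ii\eta$, and then H\"older's inequality in $(E,x_\parallel)$. In the resulting norms we return to the variables $\rho=E-r^2$ and $\rho'=E-r'^2$, and let $\eta\downarrow0$. Dominated convergence applies because $\sigma<\frac12$. We obtain
\[
|\mathcal I|\leqslant C\Big(\iint\Lambda\,\big||\rho|^{\frac j2}\varphi\big|^{p'}\frac{\ud\rho\,\ud y}{|\rho|^{1/2}}\Big)^{\frac1{p'}}\Big(\iint\Lambda'\,\big||\rho'|^{\frac{j'}2}\varphi'\big|^{p}\frac{\ud\rho'\,\ud y'}{|\rho'|^{1/2}}\Big)^{\frac1p},
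\]
where
\[
\Lambda:=\frac1{\sin\theta}\Big(1+\frac{r^2}{|r^2+\rho|}\Big)^\sigma,
\]
and $\Lambda'$ is defined in the same way from $r',\rho'$.

For $y\in\Pi$ we have $\ell_{\Pi'}(y)^2=r^2\sin^2\theta$. Hence \eqref{eq:adm} gives $\int\Lambda\,\ud\mu'(\Pi')\leqslant1$ for all $\Pi,y,\rho$. Symmetrically, $\int\Lambda'\,\ud\mu(\Pi)\leqslant1$. H\"older's inequality with respect to $\mu\otimes\mu'$ now yields \eqref{eq:bil}. The last assertion follows from \eqref{eq:BU}.
\end{proof}

\subsection{From $K$ to the wave operators}

\begin{prop}\label{prop:red}
Fix $p$ and suppose that, for every $g\in[0,1]$,
\begin{equation}\label{eq:inv}
\sup_{z\in\C^-}\|(1-gK(z))^{-1}\|_{\mathcal B(\cH)}<\infty\quad\text{and}\quad1-gK\text{ is invertible in }Y^p.
\end{equation}
Then $W^\pm$ are unitary in $L^2(X)$ and bounded in $L^p(X)$.
\end{prop}

\begin{proof}
Since $(z-H)^{-1}=(1-K(z))^{-1}G(z)$, Theorem \ref{thm:known}(vi) applies and gives unitarity. Let $f,f'\in\cS(X)$ and put
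\[
u_0:=e^{-\ii tH_0}f\,,\qquad v_0:=e^{-\ii tH_0}f'\,,\qquad u:=e^{-\ii tH}W^+f\,.
\]
All three belong to $L^2(\R_+;\cH)$, and $e^{\ii tH_0}u(t)\to f$ as $t\to\infty$. Duhamel's formula gives
\[
(1-K)u=u_0\,,\qquad\la f',W^+f\ra=\la f',f\ra+\ii\,\pair{v_0}{Vu}\,.
\]
By Lemma \ref{lem:runge} there are polynomials $q_k$ such that $\|q_k(K)\|_{(p)}$ is bounded and $q_k(K)u_0\to u$ in $L^2(\R_+;\cH)$. By \eqref{eq:form} and Lemma \ref{lem:Y}(i),
\[
|\pair{\chi(t/t_0)v_0}{Vq_k(K)\chi(t/t_0)u_0}|\leqslant C\|f'\|_{p'}\|f\|_p\,.
\]
Letting $t_0\to\infty$ and then $k\to\infty$ proves the claim for $W^+$. Complex conjugation turns $W^+$ into $W^-$.
\end{proof}

For fixed $p$ and a sufficiently small multiple of $V$, condition \eqref{eq:inv} follows from the Neumann series, by Lemma \ref{lem:free} and Proposition \ref{prop:G}. This settles the weak coupling case.

\section{$L^p$-bounds for the general case}\label{sec:gen}

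In view of Proposition \ref{prop:red}, the implication (a)$\Rightarrow$(b) is a consequence of the following result.

\begin{prop}\label{prop:inv}
If $H\geqslant\ep H_0$, then \eqref{eq:inv} holds for all $p\in(1,\infty)$ and $g\in[0,1]$.
\end{prop}

We fix $p$ and write $\tn A:=\|A\|_{(p)}+\|A\|_{(w)}$. Let $\mathfrak A$ be the completion in this norm of the algebra generated by $1$, the $K_a$, and the operators $GT$, where $T$ has a Schwartz kernel. Each element of $\mathfrak A$ acts on $Y^p$ and has a bounded symbol.

A \emph{word} is a product $K_{a_1}\cdots K_{a_l}$, and its \emph{span} is $X^{a_1}+\dots+X^{a_l}$. A word is \emph{$k$-connected} if it is a product of $k$ words each of which has span $X$. Let $\mathfrak I_k\subset\mathfrak A$ be the closed linear hull of the $k$-connected words.

\subsection{Approximation of connected words}

This Subsection does not use condition (a).

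\begin{lem}\label{lem:small}
Let $A_R$ be continuous operators on $\cU$, possessing symbols, such that $\|A_R\|_{(w)}\to0$ and $\sup_R\|A_R\|_{(q)}<\infty$ for every $q$. Then $\src{K_aA_RG}p\to0$.
\end{lem}

\begin{proof}
We claim that, for $u\in\cU$ and with $L^2$-norms over $\R_+\times X$,
\begin{equation}\label{eq:L2}
\|wu\|_{L^2}\leqslant C\|u\|_{Y^2}\,,\qquad\|Gu\|_{Y^2}\leqslant C\|w^{-1}u\|_{L^2}\,.
\end{equation}
The first bound is \eqref{eq:form} with $U=w_a^2$. For the second, let $v=J_\epsilon S_\mu\bF$ with $[\mu]\leqslant1$ and $\|\bF\|_{2,\mu}\leqslant1$. Then
\[
\pair{v}{Gu}=\pair{Gv-e^{-\ii tH_0}(Gv)(0)}{u}\,.
\]
Here $\|wGv\|_{L^2}\leqslant C$, by the first bound and Proposition \ref{prop:G}. By Lemmas \ref{lem:Y} and \ref{lem:dual}(i), $|\la f,(Gv)(0)\ra|=|\pair{e^{-\ii tH_0}f}{v}|\leqslant C\|f\|_2$. Hence $\|we^{-\ii tH_0}(Gv)(0)\|_{L^2}\leqslant C$ by Lemma \ref{lem:free}(i). Letting $\epsilon\downarrow0$ and using Lemma \ref{lem:dual}(i), we obtain \eqref{eq:L2}.

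It follows that $\|K_aA_R\|_{(2)}\leqslant C\|A_R\|_{(w)}$, so $\src{K_aA_RG}2\to0$. Since $\src{K_aA_RG}q$ is bounded for every $q$, Lemma \ref{lem:dual}(ii) applies.
\end{proof}

\begin{lem}\label{lem:compact}
The symbol of every element of $\mathfrak I_3$ extends to a norm continuous function on $\Omega$ with values in the compact operators of $\cH$.
\end{lem}

\begin{proof}
It suffices to treat a $3$-connected word $K_{a_1}\cdots K_{a_l}$. Let its first factor of span $X$ have length $k$. For $i=l,l-1,\dots,k+2$ in turn, we replace the factor $G(z)$ that precedes $V_{a_i}$ by $G(z-\ii\eta)$. We first show that each replacement produces an error which tends to $0$ as $\eta\downarrow0$, uniformly in $z$.

Let $i'<i$ be the largest index with $X^{a_{i'}}\not\perp X^{a_i}$; it exists because the first factor has span $X$. By Lemma \ref{lem:free}(i) it is enough to consider
\[
w_{a_{i'}}G(z)V_{a_{i'+1}}\cdots V_{a_{i-1}}\big(G(z)-G(z-\ii\eta)\big)w_{a_i}\,.
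\]
The potentials in the middle do not depend on $x^{a_i}$. So this expression equals
\[
\int_0^\infty e^{-\ii zs}\,w_{a_{i'}}e^{\ii sH_0^{a_i}}w_{a_i}\,M_\eta(s)\,\ud s\,,
\]
where $M_\eta(s)$ acts only on the variable $x_{a_i}$. Up to a power of $\ii$, and with $b=i-i'-1$, the operator $e^{\ii sH_0^{a_i}}M_\eta(s)$ is
\[
\int_{0<s_1<\dots<s_b<s}e^{\ii(s-s_b)H_0}V_{a_{i'+1}}\cdots V_{a_{i-1}}e^{\ii s_1H_0}(1-e^{-\eta s_1})\,\ud s_1\cdots\ud s_b\,.
\]
For $b=0$ it is $e^{\ii sH_0}(1-e^{-\eta s})$. For fixed $s$ its norm tends to $0$ with $\eta$. The norm is also bounded uniformly in $s$ and $\eta$. To see this, apply the smoothing estimate of Lemma \ref{lem:free}(i) to the two outer propagators, and the bound on $wG(z)w$ with Plancherel's theorem to the inner ones. By \eqref{eq:IO} and dominated convergence, the error tends to $0$.

The factors to the left of $V_{a_{k+1}}$ are bounded and strongly continuous on $\Omega$. It therefore remains to treat the operator
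\[
\int_{0=t_{k+1}<\dots<t_l}e^{-(\ii z+\eta)t_l}\,U_{k+1}(t_{k+1})\cdots U_l(t_l)\,e^{\ii t_lH_0}\,\ud t_{k+2}\cdots\ud t_l
\]
in $L^2(X)$. Here $U_i\in\cS(X^{a_i})$ is $V_{a_i}$, divided by $w_{a_i}$ for the two extreme indices, and
\[
U_i(t):=e^{\ii tH_0}U_ie^{-\ii tH_0}=c\int_{X^{a_i}}\widehat U_i(\xi)\,e^{\ii\xi\cdot(x+2tD)}\,\ud\xi\,.
\]
Consider the linear map $(\xi_i)\mapsto(\sum\xi_i,\sum t_i\xi_i)$ from $\bigoplus_{i>k}X^{a_i}$ to $X\times X$. It is onto if $t_i=0$ on the second factor of the word and $t_i=1$ on the third. Its minors are polynomials in the $t_i$, so it is onto for almost all $(t_{k+2},\dots,t_l)$. For such times the product of the $U_i(t_i)$ has the form
\[
\iint h(\xi,y)\,e^{\ii(\xi\cdot x+y\cdot D)}\,\ud\xi\,\ud y\,,\qquad h\in L^1(X\times X)\,.
\]
This operator is compact, since it is Hilbert--Schmidt when $h\in L^1\cap L^2$. The Riemann--Lebesgue lemma for Bochner integrals completes the proof.
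\end{proof}

Let $\mathcal D_*:=\{\phi:\widehat\phi\in C_0^\infty(X\setminus\{0\})\}$.

\begin{lem}\label{lem:rank}
Every element of $\mathfrak I_7$ is a limit in $\mathfrak A$ of finite sums of terms $A\,G|\phi\ra\la\psi|\,A'$, where $A,A'$ are words and $\phi,\psi\in\mathcal D_*$.
\end{lem}

\begin{proof}
A $7$-connected word can be written as $K_aK_{a'}K_bA''K_c$, with $A''$ a $3$-connected word. For $R\geqslant1$ put
\begin{align*}
T_R^0&:=\chi(D/R)\,V_b(x^b)\chi(x_b/R)\,\chi(D/R)\,,\\
T_R&:=(1-\chi(RD^b))\,T_R^0\,(1-\chi(RD^b))\,,
\end{align*}
and $A_R:=K_{a'}G(V_b-T_R)A''$. Fourier multipliers commute with $G$. So $\|A_R\|_{(q)}$ is bounded for every $q$, by Lemmas \ref{lem:ridge}, \ref{lem:Y}(ii), and \ref{lem:mult} and Proposition \ref{prop:G}.

Next, $w_b^{-1}T_R^0w_b^{-1}$ is uniformly bounded and converges strongly to $w_b^{-2}V_b$. By Lemma \ref{lem:compact}, it follows that $w_b^{-1}(V_b-T_R^0)A''(z)\to0$ in norm, uniformly in $z$. The terms of $A_R$ that contain $\chi(RD^b)$ tend to $0$ by Lemma \ref{lem:free}(ii). Hence $\|A_R\|_{(w)}\to0$.

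Lemma \ref{lem:small} and \eqref{eq:BU} now give $\tn{K_aA_RK_c}\to0$. So we may replace $K_b$ by $GT_R$. In Fourier variables, the kernel of $T_R$ lies in $C_0^\infty((X\setminus\{0\})^2)$. It is therefore a limit in $\cS(X\times X)$ of finite sums of $|\phi\ra\la\psi|$ with $\phi,\psi\in\mathcal D_*$. We conclude by \eqref{eq:BT} and Lemma \ref{lem:free}(i).
\end{proof}

\subsection{A commutative algebra of multipliers}

Fix non-zero $\phi_j,\psi_j\in\mathcal D_*$, $j=1,\dots,M$. For $u\in\cU$ and scalar $f\in C_0^\infty([0,\infty))$ define
\begin{gather*}
\mathsf a_jf:=G(f\phi_j)\,,\qquad(\mathsf b_ju)(t):=\la\psi_j,u(t)\ra\,,\\
\|f\|_{\cT}:=\inf\Big\{\sum_j\|u_j\|_{Y^p}:\ f=\sum_j\mathsf b_ju_j\,,\ u_j\in\cU\Big\}\,.
\end{gather*}
Let $\cT$ be the completion. Since $f\phi_k=\sum_j|\phi_k\ra\la\psi_j|u_j$, the bound \eqref{eq:BT} gives
\begin{equation}\label{eq:Bphi}
\|B(f\phi_k)\|_{Y^p}\leqslant C\src Bp\|f\|_\cT\,.
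\end{equation}
Thus $\mathsf a_j:\cT\to Y^p$ and $\mathsf b_j:Y^p\to\cT$ are bounded. Let $\mathfrak A_1\subset\mathfrak A$ be the closed subalgebra generated by $1$, the $K_a$, and the operators $\mathsf a_j\mathsf b_j=G|\phi_j\ra\la\psi_j|$.

\begin{lem}\label{lem:wiener}
There are a commutative closed unital subalgebra $\mathfrak M\subset\mathcal B(\cT)$ and a constant $C$ with the following property. For all $A\in\mathfrak A_1$ and all $j,k$, the operator $\mathsf b_jA\,\mathsf a_k$ belongs to $\mathfrak M$ and has spectral radius at most $C\|A\|_{(w)}$.
\end{lem}

\begin{proof}
Choose $R_0$ such that $\chi(D/R_0)\psi_j=\psi_j$ for all $j$. A regular multiplier $m$ satisfies $m\mathsf b_j=\mathsf b_jm\chi(D/R_0)$. So $\|m\|_{\mathcal B(\cT)}\leqslant C|m|_*$, by Lemma \ref{lem:Y}(iii). Let $\mathfrak M$ be the closure of the algebra of regular multipliers. For $l>d$, Leibniz' rule gives $|m^l|_*\leqslant C_m\,l^d(\sup|m(z)|)^{l-d}$. Hence the spectral radius of $m$ is at most $\sup|m(z)|$. The spectral radius is continuous on a commutative Banach algebra. The same bound therefore holds for every multiplier which is a limit of regular ones, both in $\mathcal B(\cT)$ and in the supremum norm of symbols. Such limits form an algebra.

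We claim that $\mathsf b_jA\,\mathsf a_k$ is such a limit when $A=K_{a_1}\cdots K_{a_l}$ is a word, possibly empty. Let $A^R$ be obtained by replacing $K_{a_i}$ with $(1-\chi(RD^{a_i}))K_{a_i}$ for all $i\geqslant2$. If $l\leqslant1$, then $A^R=A$. Otherwise $A-A^R=K_{a_1}A_R$, and $A_R$ satisfies the assumptions of Lemma \ref{lem:small}, by Lemmas \ref{lem:free}(ii) and \ref{lem:Y}(ii). By \eqref{eq:Bphi}, the multipliers $m_R:=\mathsf b_jA^R\mathsf a_k$ converge to $\mathsf b_jA\,\mathsf a_k$ in both senses.

It remains to see that $m_R$ is regular. In its symbol
\[
m_R(z)=\la\psi_j,A^R(z)G(z)\phi_k\ra\,,
\]
each $G(z)$ is adjacent to a factor that vanishes near $\xi=0$. So $m_R$ is analytic near $z=0$. Moreover, conjugation by dilations shows that $\lambda^{2l+2}m_R(\lambda^2z)$ is given by the same expression as $m_R(z)$, with $V_a(x^a/\lambda)$, $\chi(\lambda RD^a)$, and the unitary dilates of $\phi_k,\psi_j$ in place of the original ones. The operators $w^{-2}V_a(x^a/\lambda)$ and $w\,\chi(\lambda RD^a)w^{-1}$ depend smoothly on $\lambda>0$ in operator norm, and the dilates of $\phi_k,\psi_j$ do so in $\cS(X)$. Differentiating at $\lambda=1$ and using Lemma \ref{lem:free}(i), we find that $(z\partial_z)^im_R$ is bounded on $\C^-$ for every $i$. Thus $|m_R|_*<\infty$, and the claim is proved.

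If $A$ is a polynomial in the generators of $\mathfrak A_1$, then $\mathsf b_jA\,\mathsf a_k$ is a polynomial in the multipliers just treated. Its spectral radius is therefore at most
\[
\sup_z|\la\psi_j,A(z)G(z)\phi_k\ra|\leqslant C\|A\|_{(w)}\,.
\]
The general case follows by continuity.
\end{proof}

\subsection{Proof of Proposition \ref{prop:inv}}

We argue by induction on $n$. By Lemma \ref{lem:sub} we may assume \eqref{eq:inv} for all subsystems $Z\neq\{0\},X$; for $n=1$ there are none. Condition (a) and this induction hypothesis persist when $V$ is replaced by $gV$ with $g\in[0,1]$. So each of the following steps, written for $V$, applies to all $gV$.

\smallskip
\emph{Step 1: there are $Q\in\mathfrak A$ and $I\in\mathfrak I_7$ such that}
\begin{equation}\label{eq:param}
Q(1-K)=1-I\,.
\end{equation}

Let $K^Z:=GV^Z$, acting on $\cU(X)$, and let $\widetilde K^Z$ be the corresponding operator on $\cU(Z)$. We first show that, for every polynomial $e_0$,
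\begin{equation}\label{eq:tensor}
\tn{K^Ze_0(K^Z)K^Z}\leqslant C\,\tn{e_0(\widetilde K^Z)}\,,
\end{equation}
the norm on the right being that of the subsystem.

For the symbols, take the Fourier transform in $Z^\perp$. Then $K^Z(z)$ becomes the direct integral of the operators $\widetilde K^Z(z-\xi^2)$. This bounds $e_0(K^Z(z))$ in $L^2(X,\sum_{X^a\subset Z}w_a^2\,\ud x)$. That space contains $\cH$, and $K^Z(z)$ maps it boundedly into $\cH$.

For the norm in $Y^p$, let $\mu$ be the total variation of the measure that represents $V^Z$ in the proof of Lemma \ref{lem:ridge}. It is carried by hyperplanes with normal in $Z$, and $[\mu]$ is finite both in $X$ and in $Z$. For $y\in Z^\perp$ put $u_y(t):=(e^{-\ii t\Delta_{Z^\perp}}u(t))(\cdot,y)\in\cU(Z)$. By \eqref{eq:N},
\[
(K^Zu)_y=\widetilde K^Zu_y\,,\qquad\|\gamma u\|_{p,\mu}^p=\int_{Z^\perp}\|\gamma u_y\|^p_{p,\mu}\,\ud y\,.
\]
Applying \eqref{eq:BU} in $Z$ to each $u_y$ and integrating, we find
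\[
\|\gamma\,e_0(K^Z)K^Zu\|_{p,\mu}\leqslant C\|e_0(\widetilde K^Z)\|_{(p)}\|\gamma u\|_{p,\mu}\,.
\]
One more application of \eqref{eq:BU}, now in $X$, proves \eqref{eq:tensor}.

By Lemma \ref{lem:runge} and \eqref{eq:tensor}, there is a polynomial $e(\zeta)=\zeta^2e_0(\zeta)$ with $e(1)=1$ for which $\tn{e(K^Z)}$ is arbitrarily small for all $Z\neq X$. Expand $e(K)$ into words, and let $E_Z$ be the sum of the terms with span $Z$. Then $e(K^Z)=\sum_{Z'\subset Z}E_{Z'}$. Solving this triangular system expresses $S:=\sum_{Z\neq X}E_Z$ as a fixed linear combination of the $e(K^Z)$ with $Z\neq X$. So we can arrange that $\tn S<1$.

Write $e(\zeta)=1-q(\zeta)(1-\zeta)$. Then
\[
(1-S)^{-1}q(K)(1-K)=1-I_1\,,\qquad I_1:=(1-S)^{-1}E_X\in\mathfrak I_1\,.
\]
Multiplying on the left by $1+I_1+\dots+I_1^6$ gives \eqref{eq:param} with $I=I_1^7$.

\smallskip
\emph{Step 2: $(1-K(z))^{-1}$ is uniformly bounded.}

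Since $H\geqslant0$, for $z\notin[0,\infty)$ we have
\begin{equation}\label{eq:res}
(1-K(z))^{-1}=1+(z-H)^{-1}V\qquad\text{in }\mathcal B(\cH)\,.
\end{equation}
By \eqref{eq:param} and Lemma \ref{lem:compact}, the following holds:
\begin{itemize}
\item[$(*)$] if $z_k\in\C^-$, $\|f_k\|_\cH=1$, and $(1-K(z_k))f_k\to0$, then $(f_k)$ has a subsequence that converges in $\cH$.
\end{itemize}

We claim that every $z_0\in\overline{\C^-}$ can be approached by points $z\in\overline{\C^-}\setminus[0,\infty)$ along which $(z-H)^{-1}\psi$ is bounded in $\cH$, for each $\psi\in C_0^\infty(X)$. This is trivial if $z_0\notin[0,\infty)$. If $z_0=0$, take $z<0$ and use $w^2\leqslant CH_0\leqslant C\ep^{-1}H$, which follows from Hardy's inequality in each $X^a$. If $z_0>0$, take $z=z_0-\ii\eta$. The function $(1-K(z))(z-H)^{-1}\psi=G(z)\psi$ is bounded in $\cH$. If $(z-H)^{-1}\psi$ were unbounded, then by $(*)$ a normalised sequence of these functions would converge to a unit vector of $\cH$. But by Theorem \ref{thm:known}(v) that sequence tends to $0$ in $L^2_{\mathrm{loc}}$. This proves the claim. By complex conjugation, $(\bar z-H)^{-1}\psi$ is bounded along the same points.

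Now suppose that \eqref{eq:res} is not uniformly bounded on $\C^-$. By $(*)$ and Lemma \ref{lem:free}(i), there are $z_0\in\Omega$ and $f\neq0$ with $K(z_0)f=f$. Since $K(\infty)=0$, the point $z_0$ is finite. Put $f_z:=(1-K(z))f$, which tends to $0$ in $\cH$ as $z\to z_0$. By \eqref{eq:res} and the claim,
\[
\la\psi,f\ra=\la\psi,f_z\ra+\la(\bar z-H)^{-1}\psi,Vf_z\ra\longrightarrow0
\]
for every $\psi\in C_0^\infty(X)$. So $f=0$, a contradiction.

\smallskip
\emph{Step 3: $1-K$ is invertible in $Y^p$.}

By Lemma \ref{lem:rank} we can write
\[
I=S'+\sum_{j=1}^MA_j\,\mathsf a_j\mathsf b_j\,A_j'\,,\qquad\tn{S'}<1\,,
\]
with words $A_j,A_j'$ and suitable $\phi_j,\psi_j\in\mathcal D_*$. This identity shows that $S'\in\mathfrak A_1$, and hence $B_j:=(1-S')^{-1}A_j\in\mathfrak A_1$. With $Q':=(1-S')^{-1}Q$ we get
\[
Q'(1-K)=1-F\,,\qquad F:=\sum_jB_j\,\mathsf a_j\mathsf b_j\,A_j'\,.
\]
By Step 2 for all $gV$ and Lemma \ref{lem:runge}, there is a new polynomial $e(\zeta)=1-q(\zeta)(1-\zeta)$ with $\|e(K)\|_{(w)}$ arbitrarily small. Then
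\[
\big(Q'+Fq(K)\big)(1-K)=1-Fe(K)\,.
\]
The operator $Fe(K)$ factors through $\cT^M$. So $1-Fe(K)$ is invertible in $Y^p$ if and only if the matrix
\[
\Big(\delta_{jk}-\mathsf b_j\,A_j'\,e(K)B_k\,\mathsf a_k\Big)_{j,k=1}^M
\]
is invertible in $\cT^M$. By Lemma \ref{lem:wiener} its entries belong to $\mathfrak M$, and we may choose $e$ so that each $\mathsf b_jA_j'e(K)B_k\mathsf a_k$ has spectral radius less than $1/M$. Then no character of $\mathfrak M$ annihilates the determinant, so the matrix is invertible by Gelfand's theorem.

Thus $1-K$ has a left inverse in $Y^p$, and so does $1-gK$ for every $g\in[0,1]$. The set of $g\in[0,1]$ for which $1-gK$ is invertible is open and contains $0$. It is also closed, because a left invertible limit of invertible operators is invertible. Hence it is all of $[0,1]$. This completes the induction. \qed

\section{Necessity of the positivity condition}\label{sec:nec}

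We finish the proof of Theorem \ref{thm:main} by showing that (c) implies (a). We use induction on $n$ again. By Lemma \ref{lem:sub} we may assume that, for some $\ep\in(0,1]$, one has $H_0+V^Z\geqslant\ep H_0$ for all subsystems $Z\neq X$.

For a unit vector $x_0$, the sum $Z$ of those $X^a$ which are orthogonal to $x_0$ is a subsystem different from $X$. In a conical neighbourhood of $x_0$, the function $V-V^Z$ decreases rapidly. Hence there are finitely many smooth functions $\theta_i$, homogeneous of degree $0$ for $|x|\geqslant1$, and subsystems $Z_i\neq X$, such that $\sum\theta_i^2=1$ and $\theta_i^2(V-V^{Z_i})=O(\la x\ra^{-2})$. Using the localisation formula $H_0=\sum\theta_iH_0\theta_i-\sum|\nabla\theta_i|^2$ twice, we find
\begin{equation}\label{eq:IMS}
H\geqslant\sum_i\theta_i(H_0+V^{Z_i})\theta_i-C\la x\ra^{-2}\geqslant\ep H_0-C\la x\ra^{-2}\,.
\end{equation}
So the negative spectrum of $H$ is discrete. By \eqref{eq:disp}, $e^{-\ii tH}\to0$ weakly, so $H$ has no eigenvalues. Thus $H\geqslant0$.

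Since $d\geqslant3$, we can choose $p$ with $s:=d(\frac12-\frac1p)>1$. Extend $e^{-E}$ from $E\geqslant0$ to a Schwartz function on $\R$ whose moments of order at most $d$ vanish. Then $e^{-E}=\int k(t)e^{-\ii tE}\ud t$ for $E\geqslant0$, where $k\in\cS(\R)$ and $k(t)=O(|t|^d)$. Therefore \eqref{eq:disp} gives $\|e^{-H/\lambda^2}\|_{L^{p'}\to L^p}\leqslant C\lambda^{2s}$. Since $\mathbf 1_{[0,\lambda^2]}(H)\leqslant e^{1-H/\lambda^2}$, H\"older's inequality yields
\[
\big\|\mathbf 1_{|x|\leqslant R}\,\mathbf 1_{[0,\lambda^2]}(H)\big\|\leqslant C\min\{1,(R\lambda)^s\}\,,\qquad R,\lambda>0\,.
\]
Let $R$ and $\lambda$ run over $2^{\mathbb Z}$, and put $f_\lambda:=\mathbf 1_{(\lambda^2/4,\lambda^2]}(H)f$. Then
\[
R^{-1}\|\mathbf 1_{|x|\leqslant R}f\|_2\leqslant C\sum_\lambda\min\{(R\lambda)^{-1},(R\lambda)^{s-1}\}\,\lambda\|f_\lambda\|_2\,.
\]
By Young's inequality for sequences,
\[
\|\la x\ra^{-1}f\|_2^2\leqslant C\sum_\lambda\lambda^2\|f_\lambda\|_2^2\leqslant C\la f,Hf\ra\,.
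\]
Inserting this in \eqref{eq:IMS} gives $\ep H_0\leqslant CH$, which is (a). The proof of Theorem \ref{thm:main} is complete.

\end{document}
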